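# Cross–Fisher Scaling and the Temperature Scale of Bond Ordering in a Spin-Peierls System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $S=1/2$ antiferromagnetic Heisenberg chain on an adiabatic lattice with elastic constant $k$, keeping all thermal fluctuations of the lattice. We prove that a bond alternation $\delta$ lowers the magnetic ground-state energy by $\delta^{4/3+o(1)}$ per site. Hence the chain dimerizes for every $k$, with amplitude $k^{-3/2+o(1)}$ as $k\to\infty$. We then prove that bond order sets in at $T=k^{-1+o(1)}$. Above this scale the bond correlation length is $O(1/T)$. Below it the correlation length is $\exp(k^{-1+o(1)}/T)$, and the correlation function has a plateau of height $k^{-3+o(1)}$. For elastically coupled chains we prove long-range dimer order at nonzero temperature for every $k$.

**Keywords:** spin-Peierls instability, lattice fluctuation, bond alternation, random-cluster model, reflection positivity

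## 1. Introduction

An antiferromagnetic $S=1/2$ chain is expected to lower its energy by making its bonds alternate, however stiff the lattice is. This is the accepted mechanism of the transitions in TTF-CuBDT [1] and CuGeO$_3$ [2]. Cross and Fisher [3] predicted by bosonization that an alternation $\delta$ gains an energy of order $\delta^{4/3}$. This gives a dimerization $\delta_0\sim k^{-3/2}$ and, with the lattice treated in mean field, a transition temperature of order $1/k$. Logarithmic corrections [4] and amplitudes [5] have been obtained on the same field-theoretic basis.

Onishi and Miyashita [6] included the thermal fluctuation of the lattice in a quantum Monte Carlo simulation. For $k=1,2$ and up to 128 sites, they observed that the alternating bond correlation grows on cooling and approaches its ground-state value. Such data do not determine the correlation length of the infinite chain, or how the ordering temperature depends on $k$.

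Less is known rigorously. Kennedy and Lieb [7] treated the Peierls instability of free fermions. Lieb and Nachtergaele [8] proved that the Heisenberg ring has an optimal distortion of period two, but their theorem allows its amplitude to vanish. Aizenman and Nachtergaele [9] related the alternating chain to a continuous-time random-cluster model with $q=4$, for which Duminil-Copin, Li and Manolescu [10] proved crossing estimates at criticality.

Recently Chen et al. [11] obtained the exponents of the $q=4$ model on the square lattice, using scaling relations [12] and the scaling limit of the six-vertex model [13]. Ryan [14] has used six-vertex results to study spin correlations of the uniform XXZ chain. The transfer matrix and the spin Hamiltonian commute at the critical point, and bond alternation destroys this relation. To our knowledge, neither the Cross–Fisher law nor the instability for all $k$ has been proved for the Heisenberg chain.

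In this paper we prove both, and we determine the ordering scale of the fluctuating lattice. In §2 we carry one critical exponent over from the square lattice, bound the response of the spins to an arbitrary distortion, and obtain the ground-state laws. In §3 we estimate the bond correlation on both sides of $T\approx1/k$. In §4 we prove long-range order for coupled chains. §5 is a summary.

## 2. Model and Method

Let $e(\delta)$ be the ground-state energy per site of the infinite chain $\sum_i(1+(-1)^i\delta)\,\boldsymbol S_i\cdot\boldsymbol S_{i+1}$. We consider the ring

$$
H=\sum_{i=1}^N(1+\Delta_i)\bigl(\boldsymbol S_i\cdot\boldsymbol S_{i+1}-e(0)\bigr)+\frac k2\sum_{i=1}^N\Delta_i^2,\qquad |\Delta_i|\le a=0.6. \tag{1}
$$

The $\Delta_i$ are continuous classical variables, with the cutoff used in [6]. The term with $e(0)$ is a constant tension that balances the uniform pull of the spins. It replaces the fixed-length constraint of [6]. We take $N\to\infty$ along powers of two, at fixed $k$ and $T=1/\beta$. Positive constants $c,C$ may depend on the small exponents $\eta,\theta,\varepsilon$, but not on $k$, $T$ or any length unless stated.

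Write $P_i=\frac14-\boldsymbol S_i\cdot\boldsymbol S_{i+1}$ for the singlet projector and $\rho=\frac14-e(0)\in(0,1)$. The spins contribute the weight $e^{\Psi(\Delta)}$, where

$$
\Psi(\Delta)=\ln\frac{\operatorname{Tr}\exp\bigl[\beta\sum_i(1+\Delta_i)(P_i-\rho)\bigr]}{\operatorname{Tr}\exp\bigl[\beta\sum_i(P_i-\rho)\bigr]} .
$$

This function is convex. Changing or removing one bond changes it by $O(\beta)$. Up to $o(N)$, we may therefore estimate it on an open chain with no distortion near the ends.

### 2.1 Loop representation

After rotating every other spin, $2P_i=\sum_{\alpha,\alpha'}|\alpha\rangle\langle\alpha'|\otimes|\alpha\rangle\langle\alpha'|$. This form gives reflection positivity about any bond [8]. It also expands the trace into configurations of *rungs* at space-time points $(i,t)$, with weight $2^{\#\text{loops}}\prod_i((1+\Delta_i)/2)^{n_i}$, where $n_i$ is the number of rungs on bond $i$ [9]. With $\mathbb E$ the loop average of the uniform open chain,

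$$
e^{\Psi(\Delta)}=\mathbb E\prod_i(1+\Delta_i)^{n_i}e^{-\beta\rho\Delta_i}\le \mathbb E\exp\sum_i\Delta_i(n_i-\rho\beta). \tag{2}
$$

In the uniform chain, the rate for a rung at a point $z$, given all other rungs, is $g_z=1$ if the world lines on the two sides of $z$ belong to one loop, and $g_z=\frac14$ otherwise. Thus the rung density is the mean of $g_z$, and the rungs are dominated by a Poisson process of rate one.

Draw a time line through each odd bond. A rung on an odd bond cuts its line, and a rung on an even bond bridges two lines. By Euler's formula this is the continuous-time random-cluster model with $q=4$, and the uniform chain is critical [9,10]. A shift by one bond is the duality transformation. We order configurations by adding bridges and removing cuts. Then $g_z$ is increasing on even bonds and decreasing on odd bonds.

We use the following known results.

**(I) Monotonicity** [9,15]. The FKG inequality holds. The law in a region, given the outside, depends only on the induced boundary connections $\zeta$. It increases with $\zeta$, from the free to the wired condition. The FKG inequality and this monotonicity persist if the weight is multiplied by log-convex functions of the $n_i$, since these preserve the FKG lattice condition. As usual, conditioning on paths is done with time discretized.

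**(II) Crossing estimates** ([10], Theorem 1.5 and §5; [16] for the square lattice). The critical model has a unique infinite-volume measure $\phi$. A large rectangle of fixed aspect ratio, in either orientation, is crossed by an open path with probability at least $c$, whatever the configuration outside a proportionally enlarged rectangle. The same holds for dual paths.

**(III) Square-lattice exponent** ([11], Theorem 1.2). For the critical $q=4$ model on $[-r,r]^2\subset\mathbb Z^2$ and an edge at the origin,

$$
\mathbb P^{\rm wired}(\text{edge open})-\mathbb P^{\rm free}(\text{edge open})=r^{-1/2+o(1)} .
$$

By uniqueness, $\phi$ is the limit of open-chain ground states. It is invariant under a shift by one bond and has rung density $\rho$.

We record a standard consequence of (I). Let $O$ be the event that an annulus contains an open circuit separating its rims, and impose $\zeta$ beyond one rim. Suppose that, on $O$, a function $f\ge0$ is determined by the circuit farthest from that rim and the configuration on the other side of this circuit. Then

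$$
\mathbb E^\zeta[f1_O]=\sum_\gamma c_\gamma\,\mathbb P^\zeta(\gamma\text{ is open})\quad\text{increases with }\zeta, \tag{3}
$$

because the coefficients $c_\gamma\ge0$ do not depend on $\zeta$. For the dual event $O^*$ the corresponding quantity decreases.

Now let $f\ge0$ depend on a large box $B$. Let $\zeta,\zeta'$ be boundary conditions on the concentric box $B^+$ of three times the size. By (II) and (3),

$$
c\,\mathbb E^\zeta f\le\mathbb E^\zeta[f1_O]\le\mathbb E^{\rm wired}f\le C\,\mathbb E^{\rm wired}[f1_{O^*}]\le C\,\mathbb E^{\zeta'}f .
$$

Averaging over $\zeta'$ gives

$$
\mathbb E^\zeta f\le C\phi(f). \tag{4}
$$

### 2.2 Influence of the boundary

For even $w$, let $g^-(w,h)$ be the mean of $g_{(0,0)}$ in the free measure on $|i|<w$, $|t|<h$. Let $g^+(w,h)$ be its mean in the wired measure on $|i|<w-1$, $|t|<h$. The difference $D(w,h)=g^+-g^-$ decreases in both arguments. Put $D(r)=D(r,r)$, with lengths rounded where necessary.

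**Lemma 1.** $D(r)=r^{-1/2+o(1)}$.

*Proof. Step 1: infinite strips.* The two rectangles describe open chains of $L=2w$ and $L=2w-2$ sites. Label the sites $1,\dots,L$ and put $K=\sum_{j<L}P_j$. Let $\Phi$ be the product of singlets on bonds $1,3,\dots,L-1$. Then $g^\pm$ is the expectation of the central projector in the normalized state $e^{hK}\Phi$.

Add an auxiliary spin $o=L+1$, put $E_j=2P_j$, and define the double-row transfer matrix [17]

$$
\mathcal T=\operatorname{Tr}_o\bigl[(1+E_L)\cdots(1+E_1)(1+E_1)\cdots(1+E_L)\bigr].
$$

Its diagram has two rows of $L$ vertices, joined by a U-turn at each end. Each vertex is resolved into two arcs in one of two equally weighted ways, and each loop has weight 2. Replacing $e^{hK}$ by $\mathcal T^{h/2}$ therefore gives the critical $q=4$ model on a square lattice turned by $45^\circ$, with free or wired boundary as before.

We mark square-lattice quantities by a hat. In this model $\hat g=1$ if the left and right corners of the central plaquette are connected, and $\hat g=\frac14$ otherwise.

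The operators $\mathcal T$ and $K$ commute [17,18]; we recall the argument. Let $\Pi_{jl}$ exchange two unrotated spins, and put $\mathcal R_j=2\Pi_{oj}-1$ and $\mathcal M=\mathcal R_1\cdots\mathcal R_L$. Since $1+E_j=\Pi_{j,j+1}(2\Pi_{j,j+1}-1)$, we have $\mathcal T=\operatorname{Tr}_o\mathcal M^\dagger\mathcal M$. The identity $[\Pi_{j,j+1},\mathcal R_j\mathcal R_{j+1}]=2(\mathcal R_j-\mathcal R_{j+1})$ telescopes to

$$
\Bigl[\sum_{j<L}\Pi_{j,j+1},\,\mathcal M^\dagger\mathcal M\Bigr]=2\bigl[\mathcal R_L,\ \mathcal R_{L-1}\cdots\mathcal R_1\mathcal R_1\cdots\mathcal R_{L-1}\bigr].
$$

The last product does not act on site $L$, so the partial trace of the right side vanishes.

In the rotated basis of the sector $S^z=0$, both $K$ and $\mathcal T$ are nonnegative irreducible matrices, and both are positive semidefinite. They have the same Perron vector, so

$$
D(w,\infty)=\hat D(w,\infty). \tag{5}
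$$

*Step 2: rectangles.* This step applies to either model. In the wired strip, let $O$ be the event that both $h<t<2h$ and $-2h<t<-h$ contain an open left-right crossing. By (II), $\mathbb P(O^c)\le\frac14$ when $h=C_0w$ with a large constant $C_0$.

Conditioning on the outermost crossings gives $\mathbb E[g\mid O]\ge g^+(w,2h)$. Also $\mathbb E[g\mid O^c]\ge g^-(w,h)$. Hence

$$
g^+(w,2h)-g^+(w,\infty)\le\tfrac14D(w,h).
$$

Add the dual inequality for the free strip. For $d(w)=D(w,2C_0w)$, with $w$ a power of two, we obtain

$$
D(w,\infty)\le d(w)\le D(w,\infty)+\tfrac12d(w/2). \tag{6}
$$

*Step 3: the square lattice.* Take a square box centered on a plaquette. The other edges and the boundary induce a noncrossing partition $\pi$ of its four corners. This partition is stochastically coarser for wired than for free boundary. Given $\pi$, let $f_1(\pi)$ be the mean number of open sides, and $f_2(\pi)$ the mean number of connected pairs of opposite corners.

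Both functions increase strictly when $\pi$ is coarsened to $\pi'$. For $f_1$, the two laws of the sides are ordered and distinct. For $f_2$, it suffices to find a state of the sides that connects opposite corners under $\pi'$ but not under $\pi$.

- If $\pi'$ newly joins opposite corners, close all sides.
- Otherwise it newly joins neighbors $x,y$, with opposite corners $x',y'$. Since $\pi$ is noncrossing, we may assume that it does not join $x$ to $x'$. Open only the side $yx'$.

There are finitely many partitions, so $Cf_1-f_2$ and $Cf_2-f_1$ are increasing for some $C$. The wired–free differences of $f_1$ and $f_2$ are therefore comparable. By (III), rotation symmetry and monotonicity in the domain, $\hat d(w)=w^{-1/2+o(1)}$.

*Step 4.* Iterating (6) on the square lattice from $w$ down to $w^{1-\eta}$ gives

$$
\hat D(w,\infty)\le\hat d(w)\le2\hat D(w^{1-\eta},\infty)+w^{-1/2-\eta/2+o(1)} .
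$$

Since $\eta$ is arbitrary, (5) yields $D(w,\infty)=w^{-1/2+o(1)}$. Iterating (6) in continuous time down to bounded width then gives $d(w)=w^{-1/2+o(1)}$. Monotonicity proves the lemma. ∎

### 2.3 Response to an arbitrary distortion

A thermal distortion contains all wavelengths, so we need a bound that distinguishes them. For a dyadic interval $I$ of bonds define

$$
Q_I(x)=\sum_{\text{dyadic }J\subseteq I}\Bigl(\sum_{i\in J}(-1)^ix_i\Bigr)^2,\qquad Q_R=\sum_{|I|=R}Q_I .
$$

The quadratic form $Q_I$ has norm at most $2|I|$ and trace $|I|(1+\log_2|I|)$. It dominates $\sum_{i\in I}x_i^2$.

Choose $\tau_0\in[1,2)$ so that $\beta/\tau_0$ is a power of two. A *box* $B$ of side $r$ is a dyadic interval $I$ of length $r$ times a time interval of length $\tau=r\tau_0$. Put

$$
X_B=\sum_{i\in I}x_i\bigl(n_i(B)-\rho\tau\bigr),
$$

where $n_i(B)$ counts the rungs on bond $i$ inside $B$.

**Lemma 2.** For every $\eta>0$, $\ \phi(X_B^2)\le Cr^{1+\eta}Q_I(x)$.

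*Proof.* Let $V(\tau)$ be the variance of the rung number on one bond during a time $\tau$. Given the past, the rung density a time $t$ later differs from $\rho$ by at most $D(t)$. Thus

$$
V(2\tau)\le2V(\tau)+2\sqrt{V(\tau)}\int_0^\tau D(t)\,dt .
$$

This is a doubling estimate of Maxwell–Woodroofe type [19]. By Lemma 1, $\sqrt{V(\tau)/\tau}$ increases by at most $\tau^{o(1)}$ at each doubling. So $V(\tau)\le\tau^{1+o(1)}$.

Let $\Gamma(j)$ be the covariance of the rung numbers on bonds $0$ and $j$. Reflection positivity says that $(\Gamma(i+j))_{i,j\ge0}$ is positive semidefinite. As $\Gamma$ is bounded,

$$
\Gamma(j)=\int_{[-1,1]}\lambda^{|j|}\,d\nu(\lambda)
$$

with a positive measure $\nu$ of mass $V(\tau)$. We treat the two signs of $\lambda$ separately.

*Negative $\lambda$.* Cut $I$ between each pair of neighbors independently with probability $1-|\lambda|$. Then $\sum x_ix_j\lambda^{|i-j|}$ is the expected sum, over the pieces, of the squared staggered sum of $x$. Each piece is a disjoint union of at most $2(1+\log_2r)$ dyadic intervals. By the Schwarz inequality, this part of $\nu$ contributes at most $2(1+\log_2r)V(\tau)Q_I(x)$.

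*Nonnegative $\lambda$.* Let $\Omega$ be the ground state of a long even open chain. Let $K'$ be the sum of $n$ consecutive projectors, and $K''$ the sum of those that share no site with them. Only two bonds are omitted. So the commuting nonnegative operators $A'=\|K'\|-K'$ and $A''=\|K''\|-K''$ satisfy

$$
\|A'\Omega\|\le\|(A'+A'')\Omega\|\le2 .
$$

The variance of $K'$ is therefore at most 4, and so is its connected imaginary-time autocorrelation. The total rung number on these $n$ bonds then has variance at most $n\tau+4\tau^2$. Pass to $\phi$, divide by $n$, and use Fatou's lemma:

$$
\int\frac{1+\lambda}{1-\lambda}\,d\nu\le\tau .
$$

For $0\le\lambda<1$ the kernel $\lambda^{|i-j|}$ has norm $(1+\lambda)/(1-\lambda)$. This part contributes at most $\tau\sum x_i^2$. ∎

**Lemma 3.** Fix $\eta,x_0>0$ and put $q_I=|I|^{1+\eta}Q_I(x)$. If $\max|x_i|\le x_0$, then for every boundary condition $\zeta$ on $B^+$,

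$$
\ln\mathbb E^\zeta e^{X_B}\le C(\sqrt{q_I}+q_I),\qquad C=C(\eta,x_0).
$$

*Proof.* Let $r$ be the side of $B$ and put $M=2r^{\eta/3}$. Choose dyadic scales $1=r_0\le\dots\le r_n=r$ with successive ratios at most $M$ and $n=\lceil3/\eta\rceil$. For a sub-box $B'$ over the interval $I'$, put

$$
q(B')=r^{\eta/3}|I'|\,Q_{I'}(x),\qquad \Lambda_{B'}(x)=\sup_\zeta\ln\mathbb E^\zeta e^{X_{B'}},
$$

where $\zeta$ is imposed on $B'^+$. We show by induction on the scale, for all $x_0$, that

$$
\Lambda_{B'}(x)\le C\bigl(\sqrt{q(B')}+M^2q(B')\bigr). \tag{7}
$$

At bounded scales this follows from Poisson domination.

Split $B'$ into at most $M^2$ boxes $B''$ of the previous scale. They satisfy $\sum q(B'')\le q(B')$. Color them with four colors so that no two of one color touch. Hölder's inequality separates the colors. Within one color, we remove the boxes one at a time by conditioning on the outside of $B''^+$. With $s=M\sqrt{q(B')}$, this gives

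$$
\Lambda_{B'}(x)\le\tfrac14\sum\Lambda_{B''}(4x)\le C(s+s^2). \tag{8}
$$

If $s\ge1$, this proves (7).

If $0<s<1$, apply (8) to $\pm x/s$, whose entries on $I'$ are bounded by one. We get $\mathbb E^\zeta e^{|X_{B'}|/s}\le C$. Expanding the exponential,

$$
\mathbb E^\zeta e^{X_{B'}}\le1+\mathbb E^\zeta|X_{B'}|+Cs^2 .
$$

By (4) and Lemma 2, $\mathbb E^\zeta|X_{B'}|\le C\sqrt{q(B')}$, which again proves (7). The number of steps depends only on $\eta$, so (7) at the last scale is the lemma. ∎

Now partition the support of $\Delta$ into dyadic intervals of length at most $\beta/8$. Suppose that each tripled interval meets only intervals of comparable length. Suppose also that it lies in the uniform part of the chain; for a single bond this is needed only on the bond itself. Tile the cylinder by the corresponding boxes. The same coloring argument, with a bounded number of colors, gives

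$$
\ln\mathbb E\exp\sum_i\Delta_i(n_i-\rho\beta)\le C\beta\sum_I\frac{\sqrt{q_I}+q_I}{|I|}. \tag{9}
$$

Take all lengths equal to $R\le\beta/8$, and use (2) and $\sqrt q\le1+q$. We obtain the basic inequality, uniformly in the distortion:

$$
\Psi(\Delta)\le C\beta\Bigl(R^\eta Q_R(\Delta)+\frac N{R^2}\Bigr)+o(N). \tag{10}
$$

### 2.4 Dimerized ground state

**Theorem 1.** As $\delta\downarrow0$,

$$
e(0)-e(\delta)=\delta^{4/3+o(1)} .
$$

For every $k>0$, each minimizer $\delta_0\in[0,a]$ of $e(\delta)+k\delta^2/2$ is positive. As $k\to\infty$, $\delta_0=k^{-3/2+o(1)}$.

*Proof.* Take $\Delta_i=(-1)^i\delta$, so that $\Psi/\beta N\to e(0)-e(\delta)$ as $N\to\infty$ and then $\beta\to\infty$. Here $Q_R\le2NR\delta^2$. Inequality (10) with $R\approx\delta^{-2/3}$ gives $e(0)-e(\delta)\le C\delta^{4/3-\eta}$.

For the lower bound, select boxes of side $R\le\beta/8$, one in four in each direction. Let $A$ be the event that each selected box $B$ is surrounded by an open circuit in $B^+\setminus B$. By (II), $\ln\mathbb P(A)\ge-C\beta N/R^2$. Put $n_{\rm sg}=\sum(-1)^in_i$. Jensen's inequality and $\ln(1+x)\ge x-x^2$ give

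$$
\Psi\ge\ln\mathbb P(A)+\delta\,\mathbb E[n_{\rm sg}\mid A]-\delta^2\,\mathbb E\Bigl[\sum n_i\Bigm|A\Bigr]-o(N).
$$

The last expectation is at most $\ln\mathbb Ee^{\sum n_i}-\ln\mathbb P(A)\le C\beta N$.

Inside a selected box, condition on the outermost circuit. The rung density is then at least $g^+(5R,5R)$ on even bonds and, by duality, at most $g^-(5R,5R)$ on odd bonds.

The part of $n_{\rm sg}$ outside the selected boxes is increasing, so conditioning on $A$ can only raise its mean. Its unconditioned mean is $o(N)$, since at $T>0$ the bulk state of the uniform chain is translation invariant [20]. Therefore

$$
\liminf_{N\to\infty}\frac{\Psi}{\beta N}\ge c\,\delta D(5R)-\frac C{R^2}-C\delta^2 .
$$

Choose $R\approx\delta^{-2/3-\eta}$ with $\eta$ small. By Lemma 1, for small $\delta$,

$$
\liminf_{N\to\infty}\frac{\Psi}{\beta N}\ge\delta^{4/3+\eta}\qquad\text{whenever }\beta\ge16\,\delta^{-2/3-\eta}. \tag{11}
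$$

This proves the energy law. The gain exceeds $k\delta^2/2$ for small $\delta$, so $\delta_0>0$.

For large $k$, the inequality $k\delta_0^2/2\le C\delta_0^{4/3-\eta}$ gives $\delta_0\le k^{-3/2+o(1)}$. The trial value $\delta=k^{-3/2-\theta/2}$ has net gain at least $k^{-2-\theta}$, for any small $\theta>0$. Hence $C\delta_0^{4/3-\eta}\ge k^{-2-\theta}$, which gives the matching lower bound. ∎

## 3. Thermodynamic Properties

We now average over the lattice as well. Define the staggered bond correlation and its correlation length by

$$
G(r)=\lim_{N\to\infty}(-1)^r\bigl(\langle\Delta_0\Delta_r\rangle-\langle\Delta_0\rangle^2\bigr),\qquad \frac1\xi=-\limsup_{r\to\infty}\frac{\ln|G(r)|}r .
$$

**Theorem 2.** Fix a small $\varepsilon>0$ and let $k\ge k_0(\varepsilon)$.

(a) If $k^{-1+\varepsilon}\le T\le1/16$, then $\xi\le C/T$.

(b) If $T\le k^{-1-\varepsilon}$, then

$$
k^{-1-\varepsilon}\le T\ln\xi\le k^{-1+\varepsilon}.
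$$

Moreover, for all even $r$ with $k\le r\le\exp(k^{-1-\varepsilon/2}/T)$,

$$
k^{-3-\varepsilon}\le G(r)\le k^{-3+\varepsilon}.
$$

The plateau thus has the same exponent as $\delta_0^2$.

We repeatedly use a Gaussian bound. Let $\mathsf E_0$ be a centered Gaussian average with covariance at most $T/k$ times the identity. For a nonnegative quadratic form $\mathcal A$, diagonalization gives

$$
\mathsf E_0e^{\beta\mathcal A(\Delta)}\le e^{2\operatorname{Tr}\mathcal A/k}\qquad\text{if }\|\mathcal A\|\le k/4 . \tag{12}
$$

### 3.1 Decay of the bond correlation

Consider first an open chain. Integrating out the lattice multiplies the loop weight by $\prod_iv(n_i)$, where

$$
v(n)=\mathsf E\bigl[(1+\Delta)^ne^{-\beta\rho\Delta}\bigr]
$$

and $\mathsf E$ is the normalized elastic Gaussian restricted to $[-a,a]$. The function $v$ is log-convex, so (I) applies. Jensen's inequality gives $v(0)\ge1$ and, for $n\ge1$,

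$$
v(n)\ge\bigl(\mathsf E[(1+\Delta)(1-\beta\rho\Delta/n)]\bigr)^n\ge\Bigl(1-\frac1{nk}\Bigr)^n\ge1-\frac1k .
$$

Let $w$ be the largest power of two not exceeding $\min(\beta,k^{1-\varepsilon/2})$. Take a slab of $w$ bonds and condition on all rungs $\zeta$ to its left. Let $\mu^\zeta$ be the conditional measure with the factors $v$ of the slab omitted. The true conditional measure is $\mu^\zeta$ reweighted by

$$
\mathcal V=\prod_{i\in\text{slab}}v(n_i)\ge\tfrac12 .
$$

To bound the normalization, partition the slab into the maximal dyadic intervals $I$ at distance at least $2|I|$ from its edges, and the remaining single bonds. There are $O(\ln w)$ intervals, and (9) applies to $\mu^\zeta$. With $\eta=\varepsilon/8$,

$$
\frac{\sqrt{q_I}+q_I}{|I|}\le w^{-1-\eta}+2w^{1+2\eta}\frac{Q_I}{|I|}.
$$

The right side of (9) is therefore at most $C\beta/w+\beta\mathcal A(\Delta)$, where

$$
\|\mathcal A\|\le\operatorname{Tr}\mathcal A\le Cw^{1+2\eta}\ln^2w\le k/4 .
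$$

The cutoff changes the Gaussian normalization on the slab by a bounded factor. By (2) and (12),

$$
\mu^\zeta(\mathcal V)\le e^{C\beta/w}. \tag{13}
$$

Let $O$ be the event that the slab contains an open circuit around the time circle. By (II) and FKG, $\mu^{\rm free}(O)\ge e^{-C\beta/w}$.

Take a bounded observable to the right of the slab, and let $F$ be its conditional mean given all rungs up to the right edge of the slab. On $O$, the function $F$ depends only on the rightmost circuit and the rungs to its right. For $f=F-\inf F$ and for $f=\sup F-F$, (3) and (13) give

$$
\langle f\mid\zeta\rangle\ge\tfrac12e^{-C\beta/w}\mu^{\rm free}(f1_O).
$$

Add these two inequalities, using an arbitrary $\zeta$ in each. The result says that moving the conditioning left by one slab reduces the oscillation of the conditional mean by a factor $1-e^{-C\beta/w}$. The same holds with left and right exchanged.

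Thus correlations in open chains decay exponentially, uniformly in the length. Ending a chain amounts to conditioning on the absence of rungs, so local expectations have a translation-invariant limit as the ends recede. Spatial averages concentrate at this limit. The lattice distribution of the ring is translation invariant and has density at most $e^{C\beta}$ with respect to that of the open chain, so it has the same limit. Hence $G$ exists and

$$
\xi\le w\,e^{C\beta/w}.
$$

This proves (a) and the upper bound on $\xi$ in (b).

We need two more properties of $G$. Given the rungs, the $\Delta_i$ are independent, with means increasing in $n_i$. FKG then gives $G\ge0$. Reflection positivity represents $G(r)$ as the $r$-th moment of a positive measure on $[-1,1]$, as in Lemma 2. Consequently

$$
G(r')\le G(r)\le G(0)e^{-r/\xi}\qquad(r\text{ even},\ r'\ge r). \tag{14}
$$

### 3.2 Growth of the bond order

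Let $T\le k^{-1-\varepsilon}$ and $\theta=\varepsilon/20$. Write the partition function as $\mathcal Z=\mathsf E_0[e^\Psi1_{\rm cutoff}]$, where $\mathsf E_0$ is the elastic Gaussian without cutoff.

*Lower bound on $\mathcal Z$.* Substitute $\Delta_i=(-1)^i\delta+y_i$ with $\delta=k^{-3/2-\theta/2}$, and restrict to $|y_i|\le a/2$. The restriction has probability at least $(1-2e^{-\beta ka^2/8})^N$, and the restricted $y$ has mean zero. Jensen's inequality and convexity of $\Psi$ let us replace $y$ by zero in $\Psi$ and in the elastic cross term. Using (11) with $\eta=\theta/10$, we obtain for large $N$

$$
\mathcal Z\ge\exp(2\beta Nk^{-2-\theta}). \tag{15}
$$

*Windows.* Choose powers of two $M$ and $b$ within a factor two of $k^{2\theta}$ and $k^{1-3\theta}$, respectively. Set

$$
\ell=Mb,\qquad R=M\ell,\qquad m=k^{-3/2-2\theta},\qquad\sigma_i=(-1)^i\Delta_i .
$$

Let $Y_j$ be the sum of $\sigma_i$ over $jb\le i\le(j+1)b$, with weight $\frac12$ at both ends. Let $W_j=Y_j+\dots+Y_{j+M-1}$. Call window $j$ *bad* if

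$$
|W_j|\le\ell m+|Y_j|+|Y_{j+M-1}| .
$$

Since $W_{j+1}-W_j=Y_{j+M}-Y_j$, two consecutive good windows have the same sign. A reversal of the dimerization must therefore pass through a bad window.

*Cost of bad windows.* Suppose all windows with $j\in M\mathbb Z$ are bad. Then the squared staggered sums over the dyadic intervals of length $\ell$ add up to at most $C(N\ell m^2+Q_b)$. Applying the Schwarz inequality to the longer intervals,

$$
Q_R\le Q_\ell+CMQ_b+CRNm^2 .
$$

Insert this in (10), with $\eta=\theta/4$. The resulting form $\mathcal A=CR^\eta(Q_\ell+CMQ_b)$ satisfies

$$
\|\mathcal A\|\le Ck^{1-\theta/2}\le k/4,\qquad \operatorname{Tr}\mathcal A\le Nk^{3\theta}.
$$

By (12), the logarithm of the contribution of this event to $\mathcal Z$ is at most

$$
C\beta N(R^{-2}+R^{1+\eta}m^2)+2Nk^{-1+3\theta}+o(N)\le C\beta Nk^{-2-2\theta}.
$$

Here we used $\beta\ge k^{1+5\theta}$. By (15), the event has probability at most $\exp(-\beta Nk^{-2-\theta})$.

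The chessboard estimate [21] bounds the probability of an event in $n$ given blocks by the probability of its reflected copies in all blocks, raised to the power $n/\#\text{blocks}$. Badness is reflection symmetric. So for any $n$ windows with the same $j$ modulo $M$,

$$
\mathbb P(\text{all are bad})\le p_1^n,\qquad p_1=\exp(-\beta\ell k^{-2-\theta}). \tag{16}
$$

*Lower bounds on $G$ and $\xi$.* Since $|W_j|\le\ell$, a union bound gives

$$
\ell^{-2}\langle W_0W_j\rangle\ge m^2-2(j+1)p_1 .
$$

We have $\langle W_j\rangle=0$, so the left side tends to an average of values $G(r')$ with $r'\ge jb-\ell$. Take $j=r+M$, with $r$ even and $r\le\exp(\beta k^{-1-\varepsilon/2})$. Then (14) gives

$$
G(r)\ge m^2/2\ge k^{-3-\varepsilon}.
$$

At the largest such $r$, (14) also gives $\xi\ge r/(4\ln k)$. Hence $T\ln\xi\ge k^{-1-\varepsilon}$.

*Upper bound on $G$.* Put $\sigma(J)=\sum_{i\in J}\sigma_i$, and let $\mathcal B=(k/8\ell)\sum_J\sigma(J)^2$, where $J$ runs over the dyadic intervals of length $\ell$. The form $\mathcal B+C\ell^\eta Q_\ell$ has norm at most $k/4$ and trace at most $CNk/\ell$. By (10) at scale $\ell$, (12) and $\mathcal Z\ge1$,

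$$
\beta\langle\mathcal B\rangle\le\ln\langle e^{\beta\mathcal B}\rangle\le C\beta N/\ell^2 .
$$

Thus $\langle\sigma(J)^2\rangle\le C/k$. By $G\ge0$ and (14), its limit is at least $\ell^2G(\ell)/2$. For $r\ge k$ we conclude that

$$
G(r)\le G(\ell)\le \frac C{k\ell^2}\le k^{-3+\varepsilon}.
$$

This completes the proof of Theorem 2. ∎

## 4. Interchain Coupling and Long-Range Order

Place a copy of (1) at each site $x$ of a one- or two-dimensional torus of side $N$. Couple neighboring chains by the elastic energy

$$
\frac{k_\perp}2\sum_{\langle xy\rangle}\sum_i(\Delta_{x,i}-\Delta_{y,i})^2 .
$$

As in [6], the order parameter $\Delta_{\rm sg}$ is the average of $(-1)^i\Delta_{x,i}$ over all bonds.

**Theorem 3.** (a) If $k\ge k_0(\varepsilon)$ and $T\le\min(k,k_\perp)\,k^{-2-\varepsilon}$, then

$$
\liminf_{N\to\infty}\langle\Delta_{\rm sg}^2\rangle\ge k^{-3-\varepsilon}.
$$

(b) For every $k>0$ and $k_\perp>0$, $\ \liminf_N\langle\Delta_{\rm sg}^2\rangle>0$ at all sufficiently low positive temperatures.

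At fixed $k_\perp/k$, the order therefore persists up to $T=k^{-1-o(1)}$, the scale predicted by Cross and Fisher.

*Proof of (a).* The derivation of (16) applies with $N$ replaced by the total number of bonds, for the following reasons.

- The elastic Gaussian still has covariance at most $T/k$.
- A shift common to all chains costs no interchain energy.
- By Šidák's inequality [22], the probability that all $|y_{x,i}|\le a/2$ is at least the product of the individual probabilities.
- The model is also reflection positive about planes between chains.

We must also exclude opposite signs on neighboring chains. Gaussian domination [23] holds for an arbitrary single-chain measure. It states that, for any fields $h_{xy,i}$,

$$
\Bigl\langle\exp\Bigl[\beta k_\perp\sum h_{xy,i}(\Delta_{x,i}-\Delta_{y,i})\Bigr]\Bigr\rangle\le\exp\Bigl[\frac{\beta k_\perp}2\sum h_{xy,i}^2\Bigr].
$$

Call a link between neighboring chains bad at $j$ if $|W_{x,j}-W_{y,j}|\ge2\ell m$. Take $h$ equal to $\pm2m(-1)^i$ times the window weights. The exponential Chebyshev inequality shows that $n$ links with the same $j$ modulo $M$ are all bad with probability at most $p_2^n$, where

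$$
p_2=2\exp(-2\beta k_\perp\ell m^2).
$$

Consider the plane of points $(x,j)$ with $x$ along one transverse axis. Call a point defective if its window, or its link to $x+1$, is bad. Among $n$ defective points, at least $n/2M$ have the same type of defect and the same $j$ modulo $M$. So $n$ given points are all defective with probability at most $p^n$, where

$$
p=2\max(p_1,p_2)^{1/2M}\le\exp\bigl[-\beta\min(k,k_\perp)k^{-2-8\theta}\bigr]\le\exp(-k^{\varepsilon/2}).
$$

The sign of $W$ is constant along any nearest-neighbor path of nondefective points. If two points are not joined by such a path, a set of defects, connected with diagonal steps allowed, contains or surrounds one of them, or winds around the torus. There are at most $C^n$ sets of size $n$ of these kinds, apart from a factor $N^2$ for winding sets, which have $n\ge N/b$. For large $N$ the total probability is at most $Cp$. With two transverse directions, we join two points through two planes.

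Hence any two windows satisfy

$$
\ell^{-2}\langle W_{x,j}W_{y,j'}\rangle\ge m^2-Cp\ge m^2/2 .
$$

The average of $W_{x,j}/\ell$ over all windows is $\Delta_{\rm sg}$, which proves (a).

*Proof of (b).* Here constants may depend on $k$ and $k_\perp$. Let $U(s,t)$ be the ground-state energy per site of (1) with distortion $s$ on even bonds and $t$ on odd bonds. It is continuous and symmetric, and $U(t,t)=kt^2/2\ge0$. By Theorem 1, $\min U=-u<0$.

By FKG, the total rung numbers on even and odd bonds are negatively correlated. So the mixed derivative of the free energy in $s$ and $t$ is nonnegative. In the zero-temperature limit this gives

$$
U(s,t)+U(t,t')\ge U(s,t')+U(t,t)\ge-u\qquad(s\le t\le t'). \tag{17}
$$

Take $M=b=\ell=1$, so that $W_j=(\sigma_j+\sigma_{j+1})/2$. Now call window $j$ bad if $U(\Delta_j,\Delta_{j+1})\ge-u/2$. By continuity, good windows have $|W_j|\ge m$ for some $m>0$. By (17), the three distortions in two consecutive good windows cannot be monotone. So these windows have the same sign.

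Cover the bad set by finitely many small squares. Reflecting one square through the system confines all even bonds to one short interval and all odd bonds to another. The energy per bond is then at least $-0.6u$. On a small neighborhood of the minimizing pattern, taken in phase on all chains, the lowest energy per bond is at most $-0.9u$. The spin and lattice entropies per bond are bounded independently of $T$.

The chessboard estimate therefore gives (16) with $p_1=Ce^{-0.3\beta u}$. Both $p_1$ and $p_2$ tend to zero with $T$, and the contour argument of (a) applies. ∎

For a single chain with any $k>0$, including the values simulated in [6], the last estimate also shows that the sign of the alternation persists over distances $e^{c/T}$ at low temperature.

## 5. Summary

We proved that the Heisenberg chain dimerizes on an arbitrarily stiff adiabatic lattice, with the Cross–Fisher exponents for the energy gain and the amplitude. The exponent $1/2$ enters through the square-lattice theorem of Chen et al. [11]. Inequality (10) converts it into a bound for every distortion, and this allowed us to integrate over the lattice without a mean-field approximation.

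The bond correlation length changes from $O(1/T)$ to activated growth at $T=k^{-1+o(1)}$, and the activation energy has the same exponent. At that temperature the bare thermal width $\sqrt{T/k}$ of one bond is still much larger than $\delta_0$. The two become comparable only at $T=k^{-2+o(1)}$. These scales do not separate at $k=1$, which is consistent with the finding of [6] that the order and the splitting of the bond distribution appear together. Any elastic coupling $k_\perp>0$ between chains produces long-range order at low temperature.

Our estimates do not resolve the logarithmic corrections, and we have not treated the spin gap. For coupled chains we bounded the transition temperature from below only. The finite-temperature theorems are proved at constant tension, not at fixed length.
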